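\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\overline{\mathbb E}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calI}{\mathcal I}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\bV}{\mathbf V}
\newcommand{\bn}{\mathbf n}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fluct}{\operatorname{fluct}}
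\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Counting statistics of planar $\beta$-ensembles]{Gaussian counting statistics for planar $\beta$-ensembles at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for the number of particles of a two-dimensional Coulomb gas in a domain, at an arbitrary inverse temperature $\beta>0$. For the finite gas it holds on all mesoscopic and macroscopic scales in the bulk, for most positions of the domain, after division by the square root of an empirical variance which has the order of the perimeter. For every bulk scaling limit it holds, given the ergodic component, for dilates of any smooth convex domain of positive curvature, and we find the exact asymptotics of the variance. No decay of correlations and no uniqueness of the infinite ensemble is assumed.
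\end{abstract}

\subjclass[2020]{82B21; 60F05; 60G55}
\keywords{$\beta$-ensemble; counting statistics; central limit theorem; Ward's identity; structure factor; Hele-Shaw potential}

\maketitle

\section{Introduction and main results}

The simplest quantity that can be measured in a Coulomb gas is the number of particles in a given region. Since the work of Martin and Yalcin \cite{MY} (see also \cite{JLM}), this number has been expected to be asymptotically Gaussian, with a variance of the order of the perimeter. Their derivation presupposes that correlations decay quickly, which is believed to be false at low temperature. Here we obtain the Gaussian law at all temperatures.

Let $Q:\C\to\R$ be a smooth external potential with $\liminf_{z\to\infty}Q(z)/\log|z|>2$, and write $dA=\frac1\pi dxdy$. Fix $\beta>0$. The Coulomb gas $\{z_j\}_1^n$ has the law
\begin{equation}\label{gibbs}
d\Prob=\frac1{Z_n^\beta}e^{-\beta H}\,dA^{\otimes n},\qquad
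H=\sum_{i\ne j}\log\frac1{|z_i-z_j|}+n\sum_{j=1}^nQ(z_j).
\end{equation}
As in Ameur and Troedsson \cite{AT}, the gas is determinantal when $\beta=1$.

Let $\sigma$ be Frostman's equilibrium measure and $S=\supp\sigma$ the droplet \cite{ST}. For a suitable constant $c_Q$ the effective potential
$$Q_{\mathrm{eff}}(z)=Q(z)-2\int\log|z-w|\,d\sigma(w)-c_Q$$
vanishes on $S$, and $d\sigma=\d\dbar Q\cdot\1_S\,dA$. We make the customary regularity assumptions: $\d S$ is smooth, $\d\dbar Q>0$ on $S$, and $Q_{\mathrm{eff}}(z)\ge c\min\{1,\dist(z,S)^2\}$.

The Hele-Shaw potentials of \cite{AT} with regular $\d S$ are covered as well. They are infinite far from $S$, but they can be replaced there by smooth functions. By the localization estimates in \cite{A,AT}, this changes \eqref{gibbs} by $o(1)$ in total variation.

For a function $f$ we put
$$\fluct_n(f)=\sum_{j=1}^nf(z_j)-n\int f\,d\sigma .$$
We are interested in the case when $f$ is the indicator of a domain.

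Fix a bounded Lipschitz domain $\Omega$ and a probability measure $\vartheta$ on the angles $\theta\in[0,2\pi)$ such that the Fourier transform of $\1_\Omega$ satisfies
\begin{equation}\label{shape}
\int|\widehat{\1_\Omega}(e^{-i\theta}k)|^2\,d\vartheta(\theta)\le C(1+|k|)^{-3},\qquad k\in\C.
\end{equation}
There are two standard cases.
\begin{itemize}
\item $\Omega$ is a disc, or any smooth convex domain with positive curvature, and $\vartheta=\delta_0$; see \cite{He}.
\item $\Omega$ is any convex domain or any domain with $C^2$ boundary, and $\vartheta$ is uniform; see \cite{BHI}.
\end{itemize}

Let $\omega$ be the law of $q=(b,\theta)$, where $b$ is uniform in some fixed disc, which may be as small as we like, and $\theta$ is independent of $b$ with law $\vartheta$. Given points $p_n$ and scales $r_n$, consider the domains
$$\Omega_{n,q}=p_n+r_n(b+e^{i\theta}\Omega).$$
We assume that they all lie in a fixed compact set $K\subset\Int S$ and that
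$$R=R_n:=r_n\sqrt n\to\infty .$$
The macroscopic case, where $r_n$ is constant, is allowed.

To normalize the particle count we use a variance which is read off from the sample. Fix a real radial function $a\in C_c^\infty(D(0,\frac12))$ with $\int a^2\,dxdy=1$, and a window size $t_n$ such that
\begin{equation}\label{window}
T=T_n:=t_n\sqrt n\to\infty,\qquad T=o(R^{1/4}).
\end{equation}
For instance, $T=\log R$ will do. Define
\begin{equation}\label{empvar}
\calV_{n,q}=\frac1{t_n^2}\int_{\dist(u,\d\Omega_{n,q})<t_n}
\Big[\fluct_n\Big(\1_{\Omega_{n,q}}\cdot a\Big(\frac{\cdot-u}{t_n}\Big)\Big)\Big]^2du,
\qquad Z_{n,q}=\frac{\fluct_n(\1_{\Omega_{n,q}})}{\sqrt{\calV_{n,q}}},
\end{equation}
where $du$ is Lebesgue measure (and $Z_{n,q}=0$ if $\calV_{n,q}=0$). Thus $\calV_{n,q}$ adds up the squared charges seen through small windows along the boundary. Let $\Phi$ be the standard normal distribution function.

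\begin{thm}[Central limit theorem]\label{main}
For every $\beta>0$ the following holds as $n\to\infty$.
\begin{enumerate}
\item[(i)] For most positions of the domain the count is Gaussian:
$$\int\sup_{x\in\R}\big|\Prob(Z_{n,q}\le x)-\Phi(x)\big|\,d\omega(q)\to0 .$$
\item[(ii)] A single sample already displays the Gaussian law:
$$\sup_{x\in\R}\big|\omega\{q\,;\,Z_{n,q}\le x\}-\Phi(x)\big|\to0\quad\text{in probability}.$$
\item[(iii)] Under $\omega\otimes\Prob$, both $\calV_{n,q}/R$ and $R/\calV_{n,q}$ are tight, and $\calV_{n,q}/R$ is asymptotically independent of $Z_{n,q}$. Moreover $\int\E[\fluct_n(\1_{\Omega_{n,q}})^2]\,d\omega\le CR$.
\end{enumerate}
\end{thm}

For $\beta=1$, asymptotic normality of counts comes from the determinantal structure \cite{So}, and much more precise results exist for discs; see for instance \cite{Ch}. For $\beta\le1$, Boursier and Lebl\'e \cite{BL} recently proved exponential decay of correlations and uniqueness of the infinite-volume state, which is the kind of input that \cite{MY} calls for.

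For general $\beta$, central limit theorems are known for \emph{smooth} linear statistics \cite{LS,BBNY,Se}. Their fluctuations are of order one, whereas those of a count are of order $\sqrt R$ and are created on the scale of the interparticle distance. For counts, the results we know of concern only the size of the fluctuations. Lebl\'e \cite{L1} proved that the variance for a given disc is $o(R^2)$, and Lachi\`eze-Rey \cite{LR} showed how variance bounds pass from smooth statistics to discs. The upper bounds in (iii) are of this last kind; the new part of Theorem \ref{main} is the limit law.

\begin{rem}
Theorem \ref{main} differs from the determinantal theorem in two ways. It allows a small set of exceptional positions, and it does not assert that $\calV_{n,q}/R$ is asymptotically deterministic. In Section \ref{conc} we explain why we expect both features to be unavoidable if the gas crystallizes. The first one disappears in the next theorem.
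\end{rem}

\subsection{Bulk scaling limits}
By a \emph{bulk scaling limit} we mean a point process $X$ which is the weak limit, along some subsequence, of
$$\big\{\sqrt{n\,\d\dbar Q(p_n)}\,(z_j-p_n)\big\}_1^n,\qquad p_n\in K.$$
Such limits exist by \cite{AS,Th}. Whether they are unique for a given $\beta$ is one of the questions discussed in \cite[Section 6]{AT}. Each of them is translation invariant. This is a theorem of Lebl\'e \cite{L2}, stated there for the gas in a disc; we recover it in Section \ref{limits}. We write $\calI$ for the $\sigma$-field of translation invariant events, and $\nu=X-dA$, where $X$ is regarded as a counting measure.

\begin{thm}[Infinite ensembles]\label{inf}
Let $\beta>0$ and let $X$ be any bulk scaling limit.
\begin{enumerate}
\item[(i)] The ergodic components of $X$ have absolutely continuous spectral measures. More precisely, there is an $\calI$-measurable random function $\calS\ge0$ on $\C$ such that for all $g\in C_c^\infty(\C)$
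$$\E[\nu(g)\,|\,\calI]=0,\qquad \E[|\nu(g)|^2\,|\,\calI]=\frac1{4\pi^2}\int|\hat g(k)|^2\calS(k)\,dk .$$
\item[(ii)] Let $\Omega$ be a smooth convex domain with positive curvature and outward unit normal $\bn$, and put
\begin{equation}\label{vOmega}
v_\Omega=\frac1\pi\int_{\d\Omega}\int_0^\infty\calS(t\,\bn(z))\,\frac{dt}{t^2}\,|dz| .
\end{equation}
Then $v_\Omega>0$ almost surely and $\E v_\Omega<\infty$. As $R\to\infty$ we have $\Var X(R\Omega)\sim R\,\E v_\Omega$ and
$$\sup_{x\in\R}\Big|\Prob\Big(\frac{\nu(R\Omega)}{\sqrt{Rv_\Omega}}\le x\,\Big|\,\calI\Big)-\Phi(x)\Big|\to0\quad\text{in probability}.$$
\end{enumerate}
\end{thm}

In particular, if $X$ is ergodic, then $v_\Omega$ is a positive constant and $\nu(R\Omega)/\sqrt R$ converges in law to $N(0,v_\Omega)$. For the infinite Ginibre ensemble, $\calS(k)=\frac1\pi(1-e^{-|k|^2/4})$, and \eqref{vOmega} gives the familiar value $v_\Omega=|\d\Omega|/(2\pi^{3/2})$.

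\subsubsection*{Method}
Ward's identity shows that the expected local density, given the particles outside a large disc, is close to the equilibrium density. This is an argument of Mermin--Wagner type, as in \cite{Me,FP,L1,L2}, and it gives only a logarithmic rate. If the conditional bias were exactly zero, Stein's method in the form of Bolthausen \cite{Bo} would give a self-normalized central limit theorem regardless of phase transitions, as Comets and Jan\v zura \cite{CJ} showed for conditionally centered lattice fields.

The difficulty is that a bias of size $\eps$, summed along a curve of length $R$, could amount to $\eps R$, while only $o(\sqrt R)$ can be tolerated. We overcome it by applying to the bias itself the Fourier argument that Kendall \cite{Ke} used for lattice points. For most positions of the curve the sum is then only $O(\eps\sqrt R)$, so no rate is needed. In spirit this resembles the theorem of Peligrad and Wu \cite{PW} on Fourier transforms of stationary sequences at almost every frequency.

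\subsubsection*{Notational remark}
$D(z,r)$ is the open disc with center $z$ and radius $r$. The symbols $dz$, $du$, $dk$ stand for planar Lebesgue measure, $|dz|$ for arclength, $k\cdot z$ for the Euclidean scalar product, and $\hat g(k)=\int g(z)e^{-ik\cdot z}dz$. Vector fields are identified with complex-valued functions. We write $\|\cdot\|_p$ for the norm in $L^p(\Prob)$ and $\|\cdot\|$ for the norm in $L^2(\C,dz)$. We fix a radial mollifier $\phi_1\ge0$, supported in $D(0,1)$, positive on $\overline{D(0,1/2)}$ and of integral one, and put $\phi_\ell=\ell^{-2}\phi_1(\cdot/\ell)$.

\subsubsection*{Plan of this paper}
Section \ref{ward} contains the estimate on the conditional bias, and Section \ref{fourier} the Fourier bounds. Theorem \ref{main} is proved in Section \ref{clt} and Theorem \ref{inf} in Section \ref{limits}. Section \ref{conc} discusses the one-point density and crystallization.

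\section{Ward estimates}\label{ward}

The aim of this section is Lemma \ref{bias}. From now on we magnify the plane by the factor $\sqrt n$, keeping the name $z_j$ for the particles. The external potential becomes $Q_n=nQ(\cdot/\sqrt n)$, and we put
$$\mu=\sum_{j=1}^n\delta_{z_j},\qquad m(z)=\frac1\pi(\d\dbar Q\cdot\1_S)(z/\sqrt n),\qquad \nu=\mu-m\,dz .$$
Fix a compact neighbourhood $K'\subset\Int S$ of $K$, and call the points of $\sqrt nK'$ \emph{bulk points}. Near them $m\asymp1$ and $|\nabla^km|\le C_kn^{-k/2}$.

Constants $C,c$ may depend on $Q,\beta,K',\Omega,\omega,a$. They do not depend on $n$, nor on the auxiliary parameters $\ell,J,L,M$ unless this is indicated. The symbol $o(1)$ refers to $n\to\infty$ with these parameters fixed, and is uniform over bulk points and over $q$.

\subsection{Smooth statistics}
We use two known results. The first is the law of large numbers: before magnification, $\frac1n\sum\delta_{z_j}\to\sigma$ weakly in probability; see e.g. \cite{Se2}. The second is due to Serfaty.

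\begin{thm}[{\cite[Corollary 2.1]{Se}}]\label{serf}
There is $c_0>0$ with the following property. Let $z_0$ be a bulk point and $1\le\ell\le c_0\sqrt n$. If $g$ is supported in $D(z_0,\ell)$ and $|\nabla^kg|\le\ell^{-k}$ for $0\le k\le3$, then $\|\nu(g)\|_p\le C_p$ for every $p<\infty$.
\end{thm}

In \cite{Se} an exponential moment is bounded, and the statistic is centered by the thermal equilibrium measure. On compact subsets of $\Int S$ its density differs from that of $\sigma$ by $O(1/n)$ (see \cite[Section 2.1]{Se}), so the two centerings differ by $O(1)$. The lower bound on $\ell$ in \cite{Se} is a constant depending on $\beta$, which only affects $C_p$.

Taking $g\ge0$ equal to a positive constant on a smaller disc, and covering, we find
\begin{equation}\label{count}
\big\|\,|\nu|(D(z_0,\ell))\big\|_p\le C_p\ell^2,\qquad 1\le\ell\le c_0\sqrt n .
\end{equation}

\begin{lem}\label{smooth}
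Let $z_0$ be a bulk point and fix $\ell\ge1$. The following holds for large $n$.
\begin{enumerate}
\item[(a)] If $g(z,w)$ is supported in $D(z_0,\ell)^2$ and $|\nabla^kg|\le C_k\ell^{-k}$ for all $k$, then $\E|\iint g\,d\nu\, d\nu|\le C$.
\item[(b)] If $|\nabla^kg(w)|\le(\ell+|w-z_0|)^{-2-k}$ for $k\le3$, then $\|\nu(g)\|_2\le C\ell^{-2}+o(1)$.
\item[(c)] If $\zeta$ vanishes on $D(z_0,\ell)$, is constant outside $D(z_0,2\ell)$, and $|\nabla^k\zeta|\le C\ell^{-k}$ for $k\le3$, then
$$\Big\|\sup_{|z-z_0|\le\ell/2}\Big|\int\frac{\zeta(w)}{(z-w)^2}\,d\nu(w)\Big|\,\Big\|_2\le C\ell^{-2}+o(1).$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) Expand $g$ in a Fourier series on a cube of side $4\ell$ and multiply by cut-off functions in $z$ and in $w$. Each term is a product of two test functions. Theorem \ref{serf} and the Cauchy--Schwarz inequality bound its contribution by a polynomial in the frequency, while the coefficients decay rapidly.

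(b) Split $g$ smoothly into dyadic pieces, where $\ell+|w-z_0|\asymp2^j\ell\le c\sqrt n$, and a remainder. By Theorem \ref{serf} the $j$:th piece contributes at most $C(2^j\ell)^{-2}$. The remainder has the form $n^{-1}g_1(w/\sqrt n)$, where $g_1$ is bounded and Lipschitz with uniform constants. Its contribution is bounded, and it tends to zero by the law of large numbers.

(c) The integral is holomorphic for $z\in D(z_0,\ell)$. So the supremum is at most a constant times the mean of its modulus over $D(z_0,3\ell/4)$, and (b) applies to each $z$ in that disc.
\end{proof}

\subsection{The variance of the Ward field}
For a smooth compactly supported vector field $\psi$ write $\d_\psi=\sum_j\psi(z_j)\cdot\nabla_{z_j}$ and
$$W_\psi=\sum_j\dv\psi(z_j)-\beta\,\d_\psi H .$$
Up to scaling this is $2\beta\re W_n^+[\psi]$ in the notation of \cite{AT}. For fixed $n$ it is a bounded function, since the difference quotients of $\psi$ are bounded. Moving all particles by the flow of $\psi$ and differentiating the change of variables formula, we get Ward's identity
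\begin{equation}\label{wardid}
\E[\d_\psi F]=-\E[FW_\psi].
\end{equation}
It holds for every bounded measurable $F$ which has a bounded derivative along the flow.

Let $\tilde\psi$ be a second field. The Hessian of $H$ in the directions $\psi,\tilde\psi$ is
\begin{equation}\label{hess}
\begin{split}
H''(\psi,\tilde\psi)={}&\re\sum_{i\ne j}\frac{(\psi(z_i)-\psi(z_j))(\tilde\psi(z_i)-\tilde\psi(z_j))}{(z_i-z_j)^2}\\
&+2\re\int\big(\d^2Q_n\,\psi\tilde\psi+\d\dbar Q_n\,\psi\overline{\tilde\psi}\,\big)\,d\mu .
\end{split}
\end{equation}
We have $\d_\psi W_{\tilde\psi}=W_{(\psi\cdot\nabla)\tilde\psi}-\mu(\tr D\psi D\tilde\psi)-\beta H''(\psi,\tilde\psi)$, and every Ward field has mean zero. So \eqref{wardid} with $F=W_{\tilde\psi}$ gives
\begin{equation}\label{bochner}
\E[W_\psi W_{\tilde\psi}]=\E\big[\mu(\tr D\psi D\tilde\psi)+\beta H''(\psi,\tilde\psi)\big].
\end{equation}

Let $\calB f(z)=\mathrm{p.v.}\int f(w)(z-w)^{-2}dw$. Since $Q_{\mathrm{eff}}=0$ on $S$, in the interior of $\sqrt nS$ we have
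\begin{equation}\label{frost}
\d^2Q_n=-\calB m,\qquad \d\dbar Q_n=\pi m .
\end{equation}
For $\psi$ supported there, the identity $\dv f=\d f+\dbar\bar f$ gives
\begin{equation}\label{bpsi}
b_\psi(z):=\calB(m\psi)(z)-\pi m(z)\overline{\psi(z)}=-\int\frac{\dv(m\psi)(w)}{z-w}\,dw .
\end{equation}
If $\psi$ is a fixed divergence-free field, translated to a bulk point, then $\dv(m\psi)=\psi\cdot\nabla m$, and hence $\sup|b_\psi|=o(1)$.

\begin{lem}\label{onescale}
Let $\psi_0$ be a smooth field supported in $D(0,2)$ and $\psi=\psi_0((\cdot-z_0)/\ell)$, where $z_0$ is a bulk point and $\ell\ge1$. Suppose that either $\dv\psi_0=0$ or $\ell=1$. Then $\E W_\psi^2\le C+o(1)$, where $C$ depends on bounds for the derivatives of $\psi_0$, but not on $\ell$.
\end{lem}

\begin{proof}
The trace term in \eqref{bochner} has mean $O(1)$ by \eqref{count}. Put
$$k(z,w)=\Big(\frac{\psi(z)-\psi(w)}{z-w}\Big)^2,\qquad \Lambda=2\re\calB(m\psi^2)-2\pi m|\psi|^2 .$$
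By \eqref{bpsi},
$$\int k(\cdot,w)m(w)\,dw=\psi^2\calB m-2\pi m|\psi|^2-2\psi b_\psi+\calB(m\psi^2).$$
Insert $\mu=m+\nu$ in the double sum in \eqref{hess}, and use \eqref{frost} and the symmetry of $\calB$. The result is
\begin{equation}\label{split}
H''(\psi,\psi)=\re\iint_{z\ne w}k\,d\nu\,d\nu+\nu(\Lambda)-2\re\int\psi b_\psi\,(2\,d\mu-m\,dz).
\end{equation}
The mean of the last term is $o(1)$ if $\dv\psi_0=0$, and $O(1)$ if $\ell=1$. Since $\calB$ commutes with dilations and derivatives, $|\nabla^j\Lambda(w)|\le C_j\ell^2(\ell+|w-z_0|)^{-2-j}$. Thus $\E|\nu(\Lambda)|\le C+o(1)$ by Lemma \ref{smooth}(b).

It remains to estimate the double integral. Let $\zeta$ be a cut-off function equal to one on $D(z_0,4\ell)$ and supported in $D(z_0,8\ell)$. Then
$$k(z,w)=k(z,w)\zeta(z)\zeta(w)+\frac{\psi(z)^2(1-\zeta(w))+\psi(w)^2(1-\zeta(z))}{(z-w)^2}.$$
The second term contributes at most $C+o(1)$, by \eqref{count} and Lemma \ref{smooth}(c).

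We split the first term smoothly according to the dyadic size of $|z-w|$. The part where $|z-w|\le2$ is bounded by $C\ell^{-2}$ and is supported in $O(\ell^2)$ products of unit discs, so it contributes $O(1)$ by \eqref{count}. The part where $|z-w|\asymp r$, with $1\le r\le C\ell$, has derivatives of order $j$ bounded by $C_j\ell^{-2}r^{-j}$. It is a sum of $O(\ell^2/r^2)$ pieces of diameter $O(r)$, and each contributes $O(\ell^{-2})$ by Lemma \ref{smooth}(a). The total is $O(r^{-2})$, which is summable over dyadic $r$.
\end{proof}

\subsection{Translations at small cost}
A translation near $z_0$ can be cut off on any scale at bounded cost. The next lemma uses that different scales are almost orthogonal.

\begin{lem}\label{cheap}
Fix a unit vector $e$, a number $\ell\ge1$ and an integer $J\ge1$. For each bulk point $z_0$ there is a smooth field $\psi$, equal to $e$ on $D(z_0,\ell)$ and supported in $D(z_0,4^{J}\ell)$, such that $\E W_\psi^2\le C/J+o(1)$.
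\end{lem}

\begin{proof}
Let $\psi_*$ be divergence-free, equal to $e$ on $D(0,1)$ and supported in $D(0,2)$; the skew gradient of a truncated linear function will do. Put $\ell_j=4^j\ell$, $\psi_j=\psi_*((\cdot-z_0)/\ell_j)$ and $\psi=\frac1J\sum_{j=0}^{J-1}\psi_j$.

Let $i<j$. Then $\psi_j=e$ on $D(z_0,\ell_j)$, while $\psi_i$ is supported in $D(z_0,\ell_j/2)$. The trace term in \eqref{bochner} vanishes, and \eqref{hess}, \eqref{frost}, \eqref{bpsi} give
$$H''(\psi_i,\psi_j)=2\re\int\psi_i(z)\Big[\int\frac{e-\psi_j(w)}{(z-w)^2}\,d\nu(w)-b_{\psi_j}(z)\Big]d\mu(z).$$
By \eqref{count} and Lemma \ref{smooth}(c), $|\E[W_{\psi_i}W_{\psi_j}]|\le C\,16^{i-j}+o(1)$. Lemma \ref{onescale} gives the same bound for $i=j$. Now sum over $i$ and $j$.
\end{proof}

\subsection{The conditional bias}
Let $\calF_{z,M}$ be the $\sigma$-field generated by the configuration outside $D(z,M)$.

\begin{lem}\label{bias}
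For all $\eps>0$ and $L\ge1$ there is an $M$ such that
$$\big\|\E[\nu(g)\,|\,\calF_{z,M}]\big\|_2\le\eps+o(1),$$
uniformly over bulk points $z$ and smooth real functions $g$ supported in $D(z,L)$ with $|g|\le1$.
\end{lem}

\begin{proof}
Fix $s\ge L$ and $J$, and let $M=4^J(s+L)$. Let $G$ be $\calF_{z,M}$-measurable with $|G|\le1$, and put $g_y=g(\cdot-y)$ for $|y|\le s$. Take $\psi$ from Lemma \ref{cheap} with $\ell=s+L$. The flow of $\psi$ leaves $G$ unchanged. Hence by \eqref{wardid} and \eqref{count},
$$\big|e\cdot\nabla_y\E[G\mu(g_y)]\big|=\big|\E[\d_\psi(G\mu(g_y))]\big|=\big|\E[G\mu(g_y)W_\psi]\big|\le C_LJ^{-1/2}+o(1).$$
Also $\int g_ym\,dz$ varies by $o(1)$ for $|y|\le s$. Averaging in $y$ against $\phi_s$, we obtain
$$|\E[G\nu(g)]|\le\|\nu(g*\phi_s)\|_1+C_LsJ^{-1/2}+o(1)\le C_L(s^{-2}+sJ^{-1/2})+o(1),$$
where the last step uses Theorem \ref{serf}. By choosing first $s$ and then $J$, we make the conditional expectation as small as we wish in $L^1(\Prob)$. It is bounded in $L^4(\Prob)$ by \eqref{count}, and H\"older's inequality finishes the proof.
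\end{proof}

\section{Preliminary bounds on the counting statistic}\label{fourier}

We now show that the count and its empirical variance are determined, up to a small error, by a smooth local field.

Let $U_q=\sqrt n\,\Omega_{n,q}$. It is a translate of $Re^{i\theta}\Omega$, and under $\omega$ the translation vector has density at most $CR^{-2}$. Let $\calN_q$ be the $T$-neighbourhood of $\d U_q$. Since $\Omega$ is Lipschitz, the part of $\d U_q$ in any disc of radius $r$ has length $O(r)$. For $s\le r\le R$, the $s$-neighbourhood of $\d U_q$ has area $O(sR)$, and it meets any disc of radius $r$ in area $O(sr)$. We use these facts without further comment.

In this section and the following ones, $g_u=T^{-1}g((\cdot-u)/T)$ for a function $g$. For a finite signed measure $\eta$ put
$$Y_q[\eta]=R^{-1/2}\eta(U_q),\qquad \bV_q[\eta](u)=R^{-1/2}\eta(\1_{U_q}a_u)\,\1_{\calN_q}(u).$$
Then, with $Y_q=Y_q[\nu]$ and $V_q=\|\bV_q[\nu]\|^2$, we have
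$$V_q=\calV_{n,q}/R,\qquad Z_{n,q}=Y_q/\sqrt{V_q}.$$
We write $\Eb$ for expectation with respect to $\omega\otimes\Prob$.

Two formulas will be used repeatedly. By scaling, \eqref{shape} becomes
\begin{equation}\label{decay}
\int|\widehat{\1_{U_q}}(k)|^2\,d\omega(q)\le CR\,(|k|+1/R)^{-3}.
\end{equation}
Next, if $f$ is a finite measure and $g\in C_c^\infty$, Plancherel's theorem in the variable $u$ gives
\begin{equation}\label{gabor}
\int|\widehat{g_uf}(k)|^2\,du=\frac{T^2}{4\pi^2}\int|\hat g(T(k-k'))|^2\,|\hat f(k')|^2\,dk'.
\end{equation}
For $g=a$ the right side is an average of $|\hat f|^2$ against a probability density.

\begin{lem}\label{planch}
For every finite signed measure $\eta$ with compact support,
$$\int\big(Y_q[\eta]^2+\|\bV_q[\eta]\|^2\big)\,d\omega(q)\le\frac C{R^2}\int\frac{|\hat\eta(k)|^2}{(|k|+1/R)^3}\,dk .$$
\end{lem}

\begin{proof}
Apply Plancherel's theorem in the translation variable. For $Y_q$ the claim then follows from \eqref{decay}. For $\bV_q$ it suffices to show that the $\omega$-average of
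$$\calM_q(k)=\frac1R\int_{\calN_q}|\widehat{\1_{U_q}a_u}(k)|^2\,du$$
is at most $C\min\{T^3,|k|^{-3}\}$. The first bound holds because the integrand is $O(T^2)$ and $\calN_q$ has area $O(RT)$.

Let $|k|\ge1/T$ and $e=k/|k|$, and write $U=U_q$. Two integrations by parts give
\begin{equation}\label{ibp}
\widehat{\1_Ua_u}(k)=\frac{\widehat{a_u\,\d_e\1_U}(k)}{i|k|}-\frac{\widehat{(\d_ea)_u\,\d_e\1_U}(k)}{T|k|^2}-\frac{\widehat{(\d_e^2a)_u\,\1_U}(k)}{T^2|k|^2},
\end{equation}
where $\d_e$ is the directional derivative. By \eqref{decay}, the $\omega$-average of $|\widehat{\d_e\1_U}(k')|^2$ is at most $CR/|k'|$. Since $\hat g$ decays rapidly, the average of \eqref{gabor} with $f=\d_e\1_U$ is at most $CR/|k|$, both for $g=a$ and for $g=\d_ea$. The last numerator in \eqref{ibp} is $O(T)$. So the three terms contribute to the average of $\calM_q(k)$ at most
\begin{equation}\label{three}
C|k|^{-3},\qquad C|k|^{-3}(T|k|)^{-2},\qquad C|k|^{-3}(T|k|)^{-1},
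\end{equation}
respectively.
\end{proof}

Fix $L\ge2$ and define
$$\kappa=\phi_{1/L}-\phi_L,\qquad \xi=\kappa*\nu,\qquad h_q=\kappa*\1_{U_q}.$$
The variable $\xi(z)$ depends only on the particles in $D(z,L)$, and $\|\xi(z)\|_4\le C_L$ at bulk points. The function $h_q$ is bounded by $1$. It is supported within distance $L$ of $\d U_q$, because $\kappa$ has integral zero. For a function $f$ put
$$Y'_q[f]=R^{-1/2}\int h_qf\,dz,\qquad \bV'_q[f](u)=R^{-1/2}\int h_qa_uf\,dz,$$
and let $Y'_q=Y'_q[\xi]$ and $V'_q=\|\bV'_q[\xi]\|^2$.

\begin{lem}\label{approx}
We have $\Eb[Y_q^2+V_q]\le C$ and
$$\Eb\Big[(Y_q-Y'_q)^2+\big(\sqrt{V_q}-\sqrt{V'_q}\,\big)^2\Big]\le C/L+o(1).$$
\end{lem}

\begin{proof}
For a small $c>0$, let $\chi$ be a cut-off function equal to one within distance $cR$ of the union of the $U_q$, supported within distance $2cR$ of it, and with $|\nabla^k\chi|\le C_kR^{-k}$. For large $n$ we may replace $\nu$ by $\eta=\chi\nu$ in all the quantities above. We claim that
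\begin{equation}\label{spec}
\E\int_{|k|\le\lambda}|\hat\eta(k)|^2\,dk\le CR^2\min\{\lambda^4,\lambda^2\},\qquad\lambda\ge1/R .
\end{equation}
With $\ell=c/\lambda$, the left side is at most $C\,\E\|\phi_\ell*\eta\|^2$. If $\ell\ge1$, then $\E|\phi_\ell*\eta(z)|^2\le C\ell^{-4}$ by Theorem \ref{serf}, and $z$ ranges over a set of area $O(R^2)$. If $\ell<1$, the Cauchy--Schwarz inequality gives
$$\|\phi_\ell*\eta\|^2\le C\ell^{-2}\int|\eta|(D(w,2))\,d|\eta|(w),$$
and the integral has mean $O(R^2)$ by \eqref{count}. This proves \eqref{spec}.

Summing \eqref{spec} over dyadic $\lambda$ in Lemma \ref{planch} gives the first assertion. Next, $|1-\hat\kappa(k)^2|\le C\min\{1,|k|/L+1/(L|k|)\}$. So for $\eta'=\eta-\kappa*\kappa*\eta$ the same summation gives
\begin{equation}\label{band}
\Eb\big[Y_q[\eta']^2+\|\bV_q[\eta']\|^2\big]\le\frac CR+C\sum_{\lambda\text{ dyadic}}\min\Big\{\lambda,\frac1\lambda\Big\}\min\Big\{1,\frac\lambda L+\frac1{L\lambda}\Big\}^2\le\frac CR+\frac CL .
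\end{equation}

Now $Y_q[\kappa*\xi]=Y'_q$. Also $\bV'_q[\xi]$ vanishes off $\calN_q$ when $T>2L$, and on $\calN_q$
$$\bV_q[\kappa*\xi](u)-\bV'_q[\xi](u)=R^{-1/2}\int\delta^u\xi\,dz,\qquad
\delta^u(z)=\int_{U_q}\kappa(z-w)(a_u(w)-a_u(z))\,dw .$$
The function $\delta^u$ is supported in $D(u,T)$. It is $O_L(T^{-2})$ within distance $L$ of $\d U_q$, and $O_L(T^{-3})$ elsewhere since $\kappa$ is even. Thus $\int|\delta^u|\,dz\le C_L/T$, and
$$\E\|\bV_q[\kappa*\xi]-\bV'_q[\xi]\|^2\le C_L\,R^{-1}\cdot RT\cdot T^{-2}=o(1).$$
Together with \eqref{band} this proves the lemma.
\end{proof}

The next bound is the one that will be applied to the conditional bias. It requires no information about $f$ other than its size.

\begin{lem}\label{anyfield}
For every $f\in L^2(\C)$,
$$\int\big(Y'_q[f]^2+\|\bV'_q[f]\|^2\big)\,d\omega(q)\le C_LR^{-2}\|f\|^2 .$$
\end{lem}

\begin{proof}
Since $|\hat\kappa(k)|\le C_L\min\{1,|k|^2\}$, \eqref{decay} shows that the $\omega$-average of $|\hat h_q(k)|^2$ is at most $C_LR$, uniformly in $k$. By \eqref{gabor} the same is true of $\int|\widehat{a_uh_q}(k)|^2du$. Apply Plancherel's theorem in the translation variable.
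\end{proof}

\section{Central limit theorem}\label{clt}

We now prove Theorem \ref{main}. To treat its parts together, we carry along one more variable. Call a jointly measurable family of real random variables $G_q=G_{n,q}$ \emph{slow} if $|G_q|\le1$ and, for every fixed $M$,
\begin{equation}\label{slow}
\sup_{q,z}\big\|G_q-\E[G_q\,|\,\calF_{z,M}]\big\|_2=o(R^{-1/2}).
\end{equation}
By Lemma \ref{approx}, the laws of $(Y_q,V_q,G_q)$ under $\omega\otimes\Prob$ are tight. Let $(Y,V,G)$ denote a limit in law along some subsequence.

\begin{lem}\label{stein}
If $G_q$ is slow, then the conditional law of $Y$ given $(V,G)$ is $N(0,V)$.
\end{lem}

\begin{proof}
Let $f\in C_c^\infty(\R^3)$, and let $f_1$ be its derivative in the first variable. We shall prove that for each fixed $L$
\begin{equation}\label{steinid}
\Eb\big[Y'_q\,f(Y'_q,V'_q,G_q)-V'_q\,f_1(Y'_q,V'_q,G_q)\big]\to0 .
\end{equation}
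The function $yf-vf_1$ is Lipschitz in $(y,\sqrt v)$. So \eqref{steinid} and Lemma \ref{approx}, with $L\to\infty$, give $\E[Yf(Y,V,G)-Vf_1(Y,V,G)]=0$. This means that the conditional law $\gamma$ of $Y$ solves $y\gamma+V\gamma'=0$ in the sense of distributions, and hence $\gamma=N(0,V)$.

Let $\eps>0$. By Lemma \ref{bias} we can fix $M$ so that the bias
$$B(z)=\E[\xi(z)\,|\,\calF_{z,M}]$$
satisfies $\|B(z)\|_2\le\eps$ at all bulk points, for large $n$. We only need $B$ within distance $L$ of the union of the $U_q$, a set of area $O(R^2)$, and we put $B=0$ elsewhere. Lemma \ref{anyfield} gives
\begin{equation}\label{biassmall}
\Eb\big[Y'_q[B]^2+\|\bV'_q[B]\|^2\big]\le C_L\eps^2 .
\end{equation}

Fix $q$ and drop it from the notation. Write $F=f(Y',V',G)$, $F_1=f_1(Y',V',G)$ and $\xi^\circ=\xi-B$. Then
\begin{equation}\label{start}
\E[Y'F]=\E\big[Y'[B]F\big]+R^{-1/2}\int h(z)\,\E[\xi^\circ(z)F]\,dz .
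\end{equation}
Define $\Gamma$ by $\Gamma(z-w)=\int a_u(z)a_u(w)\,du$. It is supported in $D(0,T)$, with $|\Gamma|\le\Gamma(0)=1$ and $|\nabla\Gamma|\le C/T$. For any functions $g,\tilde g$ we have
\begin{equation}\label{polar}
\langle\bV'[g],\bV'[\tilde g]\rangle=\frac1R\iint h(z)h(w)\Gamma(z-w)g(z)\tilde g(w)\,dz\,dw .
\end{equation}
In particular $V'$ is the right side with $g=\tilde g=\xi$.

Let $\Gamma^*$ be equal to $1$ on $D(0,M+L)$ and to $\Gamma$ elsewhere. For $z\in\supp h$ put
$$Y^z=R^{-1/2}\int h(w)\Gamma^*(z-w)\xi(w)\,dw,\qquad G^z=\E[G\,|\,\calF_{z,M}],$$
and let $V^z$ be the part of the double integral for $V'$ in which at least one of the two variables lies in $D(z,M+L)$. Then
$$F^z=f(Y'-Y^z,\,V'-V^z,\,G^z)$$
is $\calF_{z,M}$-measurable, so that $\E[\xi^\circ(z)F^z]=0$.

Since $\int_{D(z,r)}|h|\le C_Lr$ for $r\ge1$, Minkowski's inequality gives
$$\|Y^z\|_4\le C_{L,M}TR^{-1/2},\qquad\|V^z\|_2\le C_{L,M}T/R .$$
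By Taylor's formula, \eqref{window} and \eqref{slow},
$$\|F-F^z-Y^zF_1\|_2\le C_f\big(\|Y^z\|_4^2+\|V^z\|_2+\|G-G^z\|_2\big)=o(R^{-1/2}).$$
As $\int|h|\le C_LR$, the last term in \eqref{start} therefore equals
$$\E\Big[F_1\cdot\frac1R\iint h(z)h(w)\Gamma^*(z-w)\xi^\circ(z)\xi(w)\,dz\,dw\Big]+o(1).$$
The difference $\Gamma^*-\Gamma$ is $O_{L,M}(1/T)$ and is supported in $D(0,M+L)$. Replacing $\Gamma^*$ by $\Gamma$ thus costs $O_{L,M}(1/T)=o(1)$. By \eqref{polar} we arrive at
$$\E[Y'F-V'F_1]=\E\big[Y'[B]F\big]-\E\big[\langle\bV'[B],\bV'[\xi]\rangle F_1\big]+o(1),$$
uniformly in $q$.

Now integrate over $q$. By \eqref{biassmall}, the Cauchy--Schwarz inequality and the bound $\Eb V'_q\le C+o(1)$ from Lemma \ref{approx}, the left side of \eqref{steinid} has modulus at most $C_{L,f}\,\eps+o(1)$. Since $\eps$ is arbitrary, \eqref{steinid} follows.
\end{proof}

It remains to exclude that the variance degenerates.

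\begin{lem}\label{nondeg}
We have $\Prob(Y=0)=0$. Consequently $V>0$ almost surely.
\end{lem}

\begin{proof}
Fix $q$. Choose points $w_1,\dots,w_N$ on $\d U_q$ at mutual distances at least $4$, with $N\asymp R$. Since $\Omega$ is Lipschitz, there are unit vectors $e_j$ whose scalar product with the inward normal is at least $c$, almost everywhere on $\d U_q\cap D(w_j,1)$. Put $\psi_j=e_j\phi_1(\cdot-w_j)$ and $\psi=\sum\psi_j$.

For $i\ne j$ the supports are disjoint, and \eqref{hess} reduces to
$$H''(\psi_i,\psi_j)=-2\re\iint\frac{\psi_i(z)\psi_j(w)}{(z-w)^2}\,d\mu(z)\,d\mu(w).$$
Hence $|\E[W_{\psi_i}W_{\psi_j}]|\le C|w_i-w_j|^{-2}$. A disc of radius $r\ge1$ contains $O(r)$ of the points $w_j$. Together with Lemma \ref{onescale}, this gives $\E W_\psi^2\le CR$.

We have
$$\d_\psi Y'_q=R^{-1/2}\sum_j\mu(g_j),\qquad g_j=\psi_j\cdot\nabla(\kappa*\kappa*\1_{U_q}).$$
The gradient of $\1_{U_q}$ is the inward normal times arclength. So $\int g_jm\,dz$ is the inward flux of $\kappa*\kappa*(m\psi_j)$ through $\d U_q$. In
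$$\kappa*\kappa=\phi_{1/L}*\phi_{1/L}-2\phi_{1/L}*\phi_L+\phi_L*\phi_L,$$
the first term produces the flux of $m\psi_j$ up to $O(1/L)$. The other two terms produce fields of size $O(L^{-2})$ on a part of $\d U_q$ of length $O(L)$. Thus for all large $L$
$$\frac1R\sum_j\int g_jm\,dz\ge c,$$
with $c>0$ independent of $L$.

The $g_j$ are smooth, bounded by $C_L$ and supported in $D(w_j,1)$. Given $\eps$, Lemma \ref{bias} provides an $M$ such that $|\E[\nu(g_i)\nu(g_j)]|\le C_L\eps$ whenever $|w_i-w_j|>M+1$ and $n$ is large. The remaining pairs are $O(MR)$ in number. Therefore $\|R^{-1}\sum\nu(g_j)\|_2=o(1)$.

Let $f$ be smooth, bounded and nondecreasing, with $f'$ compactly supported. By \eqref{wardid},
$$\Big|\E\Big[f'(Y'_q)\,\frac1R\sum_j\mu(g_j)\Big]\Big|=R^{-1/2}\big|\E[f(Y'_q)W_\psi]\big|\le C\sup|f| .$$
It follows that $\E f'(Y'_q)\le C\sup|f|+o(1)$, uniformly in $q$, with $C$ independent of $L$. Integrating over $q$ and letting first $n\to\infty$ and then $L\to\infty$, we get from Lemma \ref{approx} that $\E f'(Y)\le C\sup|f|$. Hence $Y$ has a bounded density. Finally, $Y=0$ on $\{V=0\}$ by Lemma \ref{stein}.
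\end{proof}

We can now conclude. By the two lemmas, in every subsequential limit $Y/\sqrt V$ is standard normal and independent of $(V,G)$. With $G_q=0$, this and Lemma \ref{approx} give part (iii). For each $x\in\R$ and each slow family, it also gives
\begin{equation}\label{test}
\Eb\big[(\1_{\{Z_{n,q}\le x\}}-\Phi(x))\,G_q\big]\to0 .
\end{equation}

Deterministic functions of $q$ are slow. Taking for $G_q$ the sign of $\Prob(Z_{n,q}\le x)-\Phi(x)$, we obtain part (i) for a fixed $x$.

For part (ii), take
$$G_q=G^*:=\omega\{q'\,;\,Z_{n,q'}\le x\}-\Phi(x).$$
If $\dist(z,\d U_{q'})>2T+M$, then $Z_{n,q'}$ is $\calF_{z,M}$-measurable. Here we use that the number of particles in $D(z,M)$ is $n$ minus the number outside. The remaining $q'$ have $\omega$-measure $O((T+M)/R)=o(R^{-1/2})$. So $G^*$ is slow, and \eqref{test} says that $\E[(G^*)^2]\to0$.

In both cases the convergence is uniform in $x$, because distribution functions are monotone and $\Phi$ is continuous. This completes the proof of Theorem \ref{main}. \qed

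\section{Counting statistics of the scaling limits}\label{limits}

We now prove Theorem \ref{inf}. Passing to a further subsequence, we may assume that $\d\dbar Q(p_n)$ converges. The rescaling which defines $X$ then differs from ours by a translation and a convergent dilation, and these do not affect the estimates above. In this section $\nu=X-dA$, and $Y_q,V_q$ are formed from this $\nu$. The bounds in Theorem \ref{serf} and \eqref{count} pass to $X$, and they give uniform integrability of the linear statistics.

\subsection{The structure factor}
Let $F$ be a bounded smooth function, with bounded derivatives, of finitely many smooth compactly supported linear statistics. For bounded $t$, the derivative in $t$ of the expectation of $F$, evaluated on the configuration shifted by $te$, is of the form $\E[\d_\psi F_t]$ with $\psi$ from Lemma \ref{cheap}. By \eqref{wardid} it is at most $C\sup|F|J^{-1/2}+o(1)$ in modulus. Letting $n\to\infty$ and then $J\to\infty$, we see that $X$ is translation invariant.

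Lemma \ref{bias} also passes to the limit, by testing against bounded continuous functions of linear statistics supported outside the disc. Thus for $g\in C_c^\infty(\C)$,
\begin{equation}\label{tail}
B_M:=\E[\nu(g)\,|\,\calF_{0,M}]\to0\quad\text{in }L^2(\Prob),\qquad M\to\infty .
\end{equation}
An invariant event can be approximated by a local event, and equally well by distant translates of that event. So $\calI\subset\calF_{0,M}$ up to null sets, and $\E[\nu(g)|\calI]=0$.

Let $\mathbf S$ be the spectral measure of the ergodic component, so that
$$\E[|\nu(g)|^2\,|\,\calI]=\frac1{4\pi^2}\int|\hat g|^2\,d\mathbf S$$
for bounded $g$ of compact support. The proof of \eqref{spec} gives $\E\,\mathbf S(\{|k|\le\lambda\})\le C\min\{\lambda^4,\lambda^2\}$ for all $\lambda>0$. Hence $\mathbf S$ has no atom at $0$, and
\begin{equation}\label{sfinite}
\E\int|k|^{-3}\,d\mathbf S(k)<\infty .
\end{equation}

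To show that $\mathbf S$ is absolutely continuous we use a classical argument from prediction theory. Let $\mathcal H_M$ be the closure in $L^2(\mathbf S)$ of the functions $\hat f$, where $f\in C_c^\infty$ is supported outside $\overline{D(0,M)}$. If $\varphi\perp\mathcal H_M$, then the tempered measure $\varphi\,d\mathbf S$ has compactly supported Fourier transform, so it has a smooth density. Hence $\varphi$ vanishes almost everywhere with respect to the singular part $\mathbf S_{\mathrm s}$ of $\mathbf S$. This shows that $\mathcal H_M\supset L^2(\mathbf S_{\mathrm s})$.

On the other hand, for a countable dense family of such $f$,
$$\E[\nu(g)\overline{\nu(f)}\,|\,\calI]=\E[B_M\overline{\nu(f)}\,|\,\calI].$$
So the projection of $\hat g$ on $\mathcal H_M$ has squared norm at most $4\pi^2\E[|B_M|^2|\calI]$. By \eqref{tail} we conclude that $\int|\hat g|^2d\mathbf S_{\mathrm s}=0$ almost surely. Since $g$ is arbitrary, $d\mathbf S=\calS\,dk$. This proves part (i).

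\subsection{The variance}
Let $\Omega$ be as in part (ii), and $\vartheta=\delta_0$. Write $\varrho(e)$ for the radius of curvature at the point where $\bn=e$, and $s(e)$ for the support function. By stationary phase \cite{He}, as $k\to\infty$ with $e=k/|k|$,
$$\widehat{\1_\Omega}(k)=\frac{\sqrt{2\pi}}{|k|^{3/2}}\Big(\sqrt{\varrho(e)}\,e^{-i(|k|s(e)-3\pi/4)}+\sqrt{\varrho(-e)}\,e^{i(|k|s(-e)-3\pi/4)}+O(|k|^{-1})\Big).$$
The width $s(e)+s(-e)$ is positive, so the Riemann--Lebesgue lemma applies to the cross term in the radial variable. We get
\begin{equation}\label{weak}
R^{-1}|k|^3|\widehat{\1_{R\Omega}}(k)|^2\longrightarrow2\pi(\varrho(e)+\varrho(-e))\quad\text{weak* in }L^\infty(\C).
\end{equation}
Put $\calM(k)=2\pi|k|^{-3}(\varrho(e)+\varrho(-e))$. Since $\calS$ is even and $|dz|=\varrho(\bn)\,d\arg\bn$ on $\d\Omega$, polar coordinates give
$$v_\Omega=\frac1{4\pi^2}\int\calM\,\calS\,dk .$$
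Now \eqref{sfinite} and \eqref{weak} show that $\E v_\Omega<\infty$ and that $R^{-1}\Var X(R\Omega)\to\E v_\Omega$.

\begin{lem}\label{erg}
Let $V_{R,T}$ be the variable $V_q$ for the domain $U=R\Omega$ and the window size $T$. Then
$$\lim_{T\to\infty}\limsup_{R\to\infty}\E|V_{R,T}-v_\Omega|=0 .$$
\end{lem}

\begin{proof}
We have $\E[V_{R,T}|\calI]=\frac1{4\pi^2}\int\calM_{R,T}\,\calS\,dk$, where $\calM_{R,T}\le C|k|^{-3}$ is the multiplier in the proof of Lemma \ref{planch}. Fix $k\ne0$. By \eqref{three}, only the first term in \eqref{ibp} survives as $T\to\infty$. It vanishes for $u$ outside the $T$-neighbourhood of $\d U$. By \eqref{gabor} and \eqref{weak}, its contribution converges, as $R\to\infty$, to
$$\frac{T^2}{4\pi^2|k|^2}\int|\hat a(T(k-k'))|^2\,(e\cdot k')^2\calM(k')\,dk',$$
and this tends to $\calM(k)$ as $T\to\infty$. By \eqref{sfinite} and dominated convergence, the lemma holds with $\E[V_{R,T}|\calI]$ in place of $V_{R,T}$.

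It remains to show that $V_{R,T}-\E[V_{R,T}|\calI]\to0$ in $L^2(\Prob)$ when $T$ is fixed. Parametrize $\d\Omega$ by arclength as $z(t)$, and write $u=Rz(t)+y\bn(t)$ with $|y|<T$. Then $du=R(1+o(1))\,dt\,dy$. Seen from $u$, the function $\1_Ua_u$ agrees, outside a set of area $o(1)$, with
$$g_{t,y}(w)=a_0(w)\,\1_{\{w\cdot\bn(t)<-y\}}.$$
On uniformly bounded functions supported in a fixed disc, the map $g\mapsto\nu(g)^2$ is uniformly continuous from $L^1(\C)$ to $L^2(\Prob)$. This follows from $\|\nu(g)\|_1\le C\int|g|$, \eqref{count} and H\"older's inequality.

Up to an arbitrarily small error in $L^2(\Prob)$, the variable $V_{R,T}$ is therefore a finite sum of terms
$$\iint_P\Psi(X-Rz(t)-y\bn(t))\,dt\,dy,$$
where $P$ is a small rectangle and $\Psi\in L^2(\Prob)$ does not depend on $R$. Since the curvature is positive,
$$\iint_Pe^{ik\cdot(Rz(t)+y\bn(t))}\,dt\,dy\to0\qquad\text{for every }k\ne0 .$$
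By the spectral theorem for the translation group, each term converges in $L^2(\Prob)$ to $|P|\,\E[\Psi|\calI]$. The claim follows.
\end{proof}

\subsection{The limit law}
Let $R_j\to\infty$. By Lemma \ref{erg} we can choose $T_j\to\infty$ so slowly that $T_j=o(R_j^{1/4})$ and $V_{R_j,T_j}\to v_\Omega$ in probability. Consider the domains $R_j(b+\Omega)$. By translation invariance, $V_q\to v_\Omega$ in $\omega\otimes\Prob$-probability.

Couple the rescaled finite ensembles with $X$ so that they converge almost surely. Almost surely $X$ has no point on a given curve. So for fixed $j$ the variables $(Y_q,V_q)$ of the finite ensembles converge to those of $X$ in $\omega\otimes\Prob$-probability. Choose $n_j$ so large that $R_j/\sqrt{n_j}\le1/j$, and that the two pairs differ by at most $1/j$ outside an event of probability $1/j$.

Apply Theorem \ref{main} along the sequence $n_j$. Part (iii) shows that $v_\Omega>0$ almost surely. Part (ii) then gives
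$$\sup_x\big|\omega\{q\,;\,Y_q\le x\sqrt{v_\Omega}\}-\Phi(x)\big|\to0\quad\text{in probability}.$$
Take conditional expectations given $\calI$. By translation invariance, $\Prob(Y_q\le x\sqrt{v_\Omega}\,|\,\calI)$ does not depend on $q$, and it is the conditional distribution function in Theorem \ref{inf}(ii). As the sequence $R_j$ was arbitrary, the theorem is proved. \qed

\section{Concluding remarks}\label{conc}

\subsection{The one-point density and the Berezin kernel}
It is asked in \cite[Section 6]{AT} whether the density oscillations observed near the edge persist in the bulk. On compact subsets of $\Int S$ they do not, as Lebl\'e's theorem \cite{L2} already indicates. Indeed, Lemma \ref{bias} shows that the rescaled one-point densities converge weakly to $1$ about every sequence of points of $K$. For Hele-Shaw potentials and $\beta\ge1/2$, the equicontinuity in \cite[Theorem 1.2]{AT} makes the convergence locally uniform.

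Theorem \ref{inf}(i) adds information about two points. By the Riemann--Lebesgue lemma, the covariance of $\nu(g)$ and $\nu(g(\cdot-z))$ tends to zero as $z\to\infty$, for every $g\in C_c^\infty(\C)$. In this weak sense the Berezin kernel of every bulk scaling limit decays away from the diagonal, at every temperature.

\subsection{Comparison with a crystal}
For a lattice, the normalized error in the circle problem has a non-Gaussian limit distribution as the radius varies \cite{HB}. The gas is expected to approach a lattice locally as $\beta\to\infty$, but by Theorem \ref{inf} its counts are Gaussian on large scales for every finite $\beta$. The thermal motion expressed by Lemma \ref{cheap} is enough to produce this change.

The following comments are heuristic. Suppose that for large $\beta$ the gas has orientational order. A boundary arc which follows a row of the crystal over a long distance should then produce a variance much larger than its length. For this reason we expect that some condition like \eqref{shape} is needed, and that exceptional positions must be allowed when $\d\dbar Q$ varies and the rows can bend. Likewise, if the orientation of the crystal is random, then $v_\Omega$ should be random for most non-circular $\Omega$. We do not prove that either phenomenon occurs.

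By Theorem \ref{main}(iii), a limit law of $\fluct_n(\1_{\Omega_{n,q}})/\sqrt R$ under $\omega\otimes\Prob$ is always a variance mixture of centered Gaussians. It is a single Gaussian exactly when the corresponding limit of $\calV_{n,q}/R$ is constant. Deciding for which $\beta$ this happens belongs to the uniqueness problem for the infinite ensemble, which we leave open.

\end{document}
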